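\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bL}{\mathbf L}
\newcommand{\be}{\mathbf e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Hb}{\mathrm H_b}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\bcd}{bcd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lab}{Lab}
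\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\title{\textbf{\textsc{Bounded cohomology of discrete subgroups\\ of Lie groups in high degrees}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-amenable discrete subgroup of a Lie group with finitely many connected components. We prove that the bounded cohomology of $\Gamma$ with trivial real coefficients is infinite dimensional, and not Hausdorff, in every degree beyond a bound depending only on the dimension of the Lie group. The group $\Gamma$ need not be finitely generated or of finite covolume. In particular, a subgroup of $\mathrm{GL}_d(\mathbb Z)$ is boundedly acyclic if and only if it is virtually solvable.
\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Let $\bL$ be a Lie group with finitely many connected components, and let $\Gamma$ be a discrete subgroup of $\bL$. Write $\Hb^n(\Gamma)$ for the bounded cohomology of $\Gamma$ with trivial real coefficients, $\mathrm N^n(\Gamma)$ for the subspace of classes of seminorm zero, and $\overline{\mathrm H}{}_b^n(\Gamma):=\Hb^n(\Gamma)/\mathrm N^n(\Gamma)$. Put $\bcd(\Gamma):=\sup\{n:\Hb^n(\Gamma)\neq0\}$ (see \cite{Loeh}). A group is \emph{boundedly acyclic} if its $\bcd$ is $0$.

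Amenable groups are boundedly acyclic \cite{Johnson,Gromov}. The converse fails \cite{MM}, even for finitely presented groups \cite{FFLM}, and boundedly acyclic groups can contain non-abelian free subgroups. Hence the Tits alternative does not decide which discrete subgroups of Lie groups are boundedly acyclic. This paper settles that problem.

The closest earlier work is that of Monod and Zhou \cite{MZ}. They prove that a non-abelian free group has infinite dimensional $\Hb^n$ for all $n\ge2$, and deduce non-vanishing in all degrees for every non-amenable group, but with non-trivial dual coefficients. For trivial coefficients, their theorem passes to acylindrically hyperbolic groups by the extension theorem of Frigerio, Pozzetti and Sisto \cite{FPS}, and this covers the discrete subgroups of simple Lie groups of rank one. In higher rank there is no such extension theorem. Indeed, irreducible lattices of higher rank have finite dimensional $\Hb^2$ by Burger and Monod \cite{BM}, and Monod \cite{Monod10} shows that below twice the rank the bounded cohomology of a lattice in a simple group comes from the ambient group. For an arbitrary non-amenable discrete subgroup, say an arbitrary Zariski dense subgroup of $\mathrm{SL}_3(\mathbb Z)$, we know of no result in the literature that gives a non-zero class of positive degree. We prove in Section \ref{endofproof}:

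\begin{thm}\label{main}
There is an integer $n_0$, depending only on $\dim\bL$, with the following property. If $\Gamma\subseteq\bL$ is discrete and non-amenable and $n\geq n_0$, then there are a constant $C$ and a linear map $\iota:\ell^\infty\to\Hb^n(\Gamma)$ such that
\[
C^{-1}\limsup_\nu|a_\nu|\le\|\iota(a)\|\le C\limsup_\nu|a_\nu|
\]
for all $a=(a_\nu)_{\nu\geq1}$, and such that $\iota(a)=0$ implies $a_\nu=O(2^{-\nu})$. In particular, both $\overline{\mathrm H}{}_b^n(\Gamma)$ and $\mathrm N^n(\Gamma)$ have the dimension of the continuum.
\end{thm}

\begin{cor}
For a discrete subgroup $\Gamma\subseteq\bL$, we have $\bcd(\Gamma)=0$ if $\Gamma$ is amenable, and $\bcd(\Gamma)=\infty$ otherwise.
\end{cor}

If $\mathcal O$ is the ring of integers of a number field, then $\mathrm{GL}_d(\mathcal O)$ is discrete in $\mathrm{GL}_d(\mathcal O\otimes\R)$. Together with \cite{Tits}, this gives the following alternative.

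\begin{cor}
A subgroup of $\mathrm{GL}_d(\mathcal O)$ either is virtually solvable, or has infinite dimensional reduced bounded cohomology in all degrees $n\ge n_0(d,\mathcal O)$.
\end{cor}

\begin{rmk}
The conclusion of Theorem \ref{main} also holds for every countable group that surjects onto $\Gamma$ (Lemma \ref{testlemma}). The first groups with $\mathrm N^n\neq0$ were found by Soma \cite{Soma}. Our bound $n_0$ is very large, and we do not treat non-discrete linear groups; see Section \ref{further}.
\end{rmk}

\subsection*{Sketch of the proof of Theorem \ref{main}}

The essential case is that of a Zariski dense discrete group of isometries of a symmetric space $X$. We construct uniformly bounded cocycles on $\Gamma$ that take the value $1$ on chains of bounded norm and arbitrarily small boundary. The chains come from a free monoid, by the convex splitting argument of \cite{MZ}. We map them to $\Gamma$ using generic loxodromic elements of rapidly increasing lengths. Their simplices then lie along certain paths in $X$, which we call segments.

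Each segment carries a cocycle, and we sum these cocycles over all $\Gamma$-translates, as in the constructions of Brooks \cite{Brooks}, Hull--Osin \cite{HO} and \cite{FPS}. In negative curvature a given simplex receives boundedly many contributions. In higher rank this fails, since segments can slide along flats. We overcome this in three steps.

First, it is enough to define cocycles on tuples that lie near a flat (Proposition \ref{flatchains}). This is a coarse version, for symmetric spaces, of Monod's flatmate theorem for buildings \cite{Flatmates}. Second, we attach to each point of $X$ a bounded set of vertices of a given segment, its labels. In high degree, the cocycle of the segment can be made to vanish on a tuple whenever a small set of vertices meets the label sets of all its points (Lemma \ref{inactive}). Third, if there is no such small set and the tuple lies near a flat, then the segment is determined locally by two points of the tuple and one direction of the flat (Proposition \ref{pinning} and Lemma \ref{coincidence}). Hence all contributing segments pass through a bounded number of vertices, and a summation by parts bounds their sum.

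\section{Preliminaries}

\subsection{General notation}

For a set $Y$, let $C_q(Y)$ be the real vector space with basis $Y^{q+1}$, with the usual boundary $\partial$ and the $\ell^1$-norm. The bounded $\Gamma$-invariant functions on $\Gamma^{\bullet+1}$, with the dual differential $d$, compute $\Hb^\bullet(\Gamma)$. For a monoid $S$, let $B_q(S)$ be the real vector space with basis the symbols $[s_1|\cdots|s_q]$, with the bar differential and the $\ell^1$-norm. If $S$ is a group, an invariant cochain is evaluated on $[s_1|\cdots|s_q]$ through the tuple $(1,s_1,s_1s_2,\ldots,s_1\cdots s_q)$.

\subsection{Preliminaries on flags and flats}\label{flags}

We refer to \cite{Benoist} and \cite[Chapter 6]{BQ} for the facts recalled here. Let $G\neq1$ be a connected semisimple Lie group with trivial center and no compact factor. It is the identity component of the real algebraic group $\Aut(G)$. Fix a Cartan decomposition $G=K\exp(\fa^+)K$, with Cartan projection $\mu:G\to\fa^+$, simple roots $\alpha_1,\ldots,\alpha_r$, and Weyl group $W$ with longest element $w_0$. We choose representatives of $W$ in $K$. Let $P=MAU$ be the corresponding minimal parabolic subgroup, $\overline U$ the opposite unipotent subgroup, and $P_1,\ldots,P_r$ the maximal parabolic subgroups containing $P$.

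Put $X:=G/K$, with base point $o$ and the Killing metric $d(\cdot,\cdot)$. The elements of $\cF:=G/P$ are called \emph{flags}, and those of $\cD:=\coprod_iG/P_i$ are called \emph{directions}. For $\xi=gP$, put $\xi^i:=gP_i$. We fix metrics $\dist$ on the compact spaces $\cF$ and $\cD$. The group $\Aut(G)$ acts on $\cF$ and $\cD$, which are sets of parabolic subgroups, and it acts properly by isometries on $X$.

A pair of flags is \emph{opposite} if it has the form $(\xi^-,\xi^+)=(hw_0P,hP)$, where $h\in G$ is then unique modulo $MA$. Such a pair determines the \emph{flat} $hAo\subseteq X$. We call the $\psi_w(\xi^-,\xi^+):=hwP$ (resp., the $hwP_i$), for $w\in W$, the \emph{flags} (resp., the \emph{directions}) of the pair or of the flat. The maps $\psi_w$ are rational.

For each $i$, fix an irreducible representation $V_i$ of $G$ whose highest weight $\chi_i$ is a positive multiple of the $i$-th fundamental weight, and whose highest weight space is a line $\R\be_i$. Its stabilizer is $P_i$, so we regard $G/P_i$ as a set of lines in $V_i$. Give $V_i$ a $K$-invariant Euclidean norm with orthogonal weight spaces and $\|\be_i\|=1$. The operator norm of $g\in G$ on $V_i$ is $\|g\|_i=e^{\chi_i(\mu(g))}$. If $\varpi_i$ is the orthogonal projection onto $\R\be_i$, then
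\begin{equation}\label{rankone}
e^{-\chi_i(H)}\exp(H)=\varpi_i+O(e^{-\alpha_i(H)})\quad\text{on $V_i$, for }H\in\fa^+.
\end{equation}
If $g=k\exp(\mu(g))l$ with $k,l\in K$ and $\mu(g)$ regular, put $g^+:=kP$ and $g^-:=(g^{-1})^+$. As long as $(g^-,\xi)$ stays in a given compact set of opposite pairs, there is $c>0$ with
\begin{equation}\label{expansion}
\|gx\|\ge c\,\|g\|_i\|x\|\quad\text{for }x\in\xi^i,
\end{equation}
and $\dist(g\xi,g^+)\to0$ uniformly as $\min_i\alpha_i(\mu(g))\to\infty$. The inequality (\ref{expansion}) persists, with $c/2$, for lines close to $\xi^i$.

\subsection{Test systems and approximate cycles}\label{tests}

\begin{dfn}
Let $E$ be a subgroup of a group $\Gamma$. A \emph{test system} of degree $n$ for $(\Gamma,E)$ consists, for each $\nu\ge1$, of a bounded $\Gamma$-invariant function $b_\nu$ on $\Gamma^n$ with $b_\nu(1,\ldots,1)=0$, a free group $F_\nu$, a homomorphism $\rho_\nu:F_\nu\to E$ and a chain $Z_\nu\in B_n(F_\nu)$, such that for some constant $C$:
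\begin{description}
\item[{[T1]}] $\sum_\nu|db_\nu(x)|\le C$ for all $x\in\Gamma^{n+1}$;
\item[{[T2]}] $\|Z_\nu\|\le C$ and $\|\partial Z_\nu\|\le2^{-\nu}$;
\item[{[T3]}] $\langle db_\nu,\rho_{\nu'}Z_{\nu'}\rangle$ is $1$ if $\nu=\nu'$, and $0$ otherwise.
\end{description}
\end{dfn}

\begin{lem}\label{testlemma}
If a quotient of a countable group $\Gamma$ admits a test system of degree $n$, then the conclusion of Theorem \ref{main} holds for $\Gamma$ in degree $n$.
\end{lem}
\begin{proof}
Pulling back the $b_\nu$ and lifting the $\rho_\nu$, we get a test system for $(\Gamma,\Gamma)$. Let $\iota(a)$ be the class of the bounded cocycle $\omega_a:=\sum_\nu a_\nu\,db_\nu$. Removing finitely many terms does not change this class, so [T1] gives the upper bound. For any bounded invariant cochain $b$ we have
\[
|\langle\omega_a-db,\rho_\nu Z_\nu\rangle-a_\nu|\le2^{-\nu}\|b\|_\infty .
\]
This gives the lower bound and the statement on $\ker\iota$. Thus $\ell^\infty/c_0$ embeds in $\overline{\mathrm H}{}_b^n(\Gamma)$, and the sequences $(\nu^{-s})_\nu$, for $s>0$, give linearly independent classes in $\mathrm N^n(\Gamma)$. Neither dimension exceeds the continuum, since $\Gamma$ is countable.
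\end{proof}

For $n\ge2$, let $Q$ be the fundamental group of a closed oriented hyperbolic $n$-manifold \cite{Borel}, and let $Z\in B_n(Q)$ be a fundamental cycle. The signed volume of geodesic simplices is a bounded, alternating, $Q$-invariant cocycle $\vol:Q^{n+1}\to\R$ \cite[Section 1.2]{Gromov}. We normalize it by $\langle\vol,Z\rangle=1$. Fix a finite alphabet $\Sigma$ and a surjection from the free monoid $\Sigma^*$ onto $Q$. The next statement is a variant, for monoids, of \cite[Theorem 3.1]{MZ}. It is proved in the Appendix.

\begin{pro}\label{approx}
For every $\varepsilon>0$, there is a chain $\widetilde Z\in B_n(\Sigma^*)$ that maps to $Z$ and satisfies $\|\widetilde Z\|\le\|Z\|$ and $\|\partial\widetilde Z\|\le\varepsilon$.
\end{pro}

\section{Flat chains}

Call a subset or a tuple of $X$ \emph{$R$-flat} if it lies in the open $R$-neighborhood of some flat. In this section we replace simplices in $\Gamma$ by bounded chains of $R$-flat tuples. The idea is due to Bucher and Monod \cite{BuMo}. As in Monod's proof for buildings \cite{Flatmates}, we use nerves with controlled support.

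\begin{lem}\label{sector}
There is a constant $R_1$ such that, for every flat $F$ and every $z\in F$, there are $k\in K$ and $H\in\fa^+$ for which $kP$ is a flag of $F$ and $d(z,k\exp(H)o)\le R_1$.
\end{lem}
\begin{proof}
Write $F=hAo$ with $z=ho$, and $h=k_1al$ with $k_1,l\in K$ and $a=\exp(H)$, $H\in\fa^+$. Every flag is opposite to one of the $wP$, so the open sets $\overline UPw^{-1}$ cover $K$. By compactness, $lw=\bar ub$ for some $w\in W$, with $\bar u\in\overline U$ and $b\in P$ in fixed compact sets. The element $k_1a\bar ua^{-1}$ is bounded, so it equals $kp$ with $k\in K$ and $p\in AU$ bounded. Therefore
\[
hw=ka\cdot(a^{-1}pa)\,b,
\]
and $(a^{-1}pa)b$ is a bounded element of $P$. Hence $kP=hwP$, and $d(ho,kao)$ is bounded.
\end{proof}

\begin{pro}\label{flatchains}
Let $\Gamma\subseteq\Aut(G)$ be a subgroup, $R_0>0$ and $n\ge1$. There are constants $R\geq R_0$ and $C$, and a $\Gamma$-equivariant chain map $\Phi:C_q(\Gamma)\to C_q(X)$, $q\le n$, with the following properties. For every tuple $x$ in $\Gamma$, the chain $\Phi(x)$ is an integral combination of $R$-flat tuples and has norm at most $C$. If the tuple $xo$ is $R_0$-flat, then $\Phi(x)=xo$.
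\end{pro}
\begin{proof}
We first claim that an integral cycle of degree $q\geq1$ and norm at most $B$, made of $R'$-flat tuples, bounds an integral chain of $(R'+R_1)$-flat tuples whose norm is bounded in terms of $q$, $B$ and $|W|$.

Choose at most $B$ flats such that each tuple of the cycle lies in the open $R'$-neighborhood of one of them. Let $\mathcal U$ consist of these neighborhoods, together with the open $(R'+R_1)$-neighborhoods of the flats $kAo$, where $k\in K$ and $kP$ is a flag of a chosen flat. All members of $\mathcal U$ are convex. By Lemma \ref{sector}, the members of the second kind cover $\bigcup\mathcal U$. They all contain $o$, so $\bigcup\mathcal U$ is star-shaped. By the nerve theorem, the nerve of $\mathcal U$ is contractible.

Let $Y$ consist of the vertices of the cycle and of one point in each non-empty intersection of members of $\mathcal U$. The full simplices on the sets $Y\cap N$, for $N\in\mathcal U$, have the same nerve as $\mathcal U$. Their union is therefore a contractible simplicial complex, and the cycle bounds in it. Since $|Y|$ is bounded, only finitely many complexes and cycles occur up to isomorphism. This proves the claim.

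Now define $\Phi$ by induction on the degree, on representatives of the free $\Gamma$-orbits of tuples. If $xo$ is $R_0$-flat, then so are its faces, and we put $\Phi(x):=xo$. This covers degrees $0$ and $1$. Otherwise, let $\Phi(x)$ be a filling of $\Phi(\partial x)$ given by the claim.
\end{proof}

\section{Segments and labels}\label{segments}

This section contains the geometric part of the proof. We define segments in Section \ref{defseg}, show in Section \ref{coinc} that a direction seen with high precision determines a segment locally, and study labels in Sections \ref{labels} and \ref{nearflat}.

Until Section \ref{endofproof}, we fix a discrete subgroup $\Gamma\subseteq\Aut(G)$ and a subgroup $E\subseteq\Gamma\cap G$ that is Zariski dense in $G$, and we assume:
\begin{equation}\label{faithful}
\text{no element of $\Gamma\setminus\{1\}$ centralizes a simple factor of $G$.}
\end{equation}
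By \cite[Section 3]{Benoist}, $E$ contains a loxodromic element $g_0$, that is, one whose Jordan projection $\lambda\in\fa^+$ is regular. Moreover, $E$ has a unique minimal closed invariant subset $\Lambda\subseteq\cF$, and $\Lambda$ contains the attracting and repelling fixed flags $a^\pm$ of $g_0$. Fix compact neighborhoods $O^\pm$ of $a^\pm$ such that all pairs in $O^-\times O^+$ are opposite. Fix a compact set $\cB=M\cB\subseteq G$ such that each of these pairs equals $b^{-1}(w_0P,P)$ for some $b\in\cB$, and fix $R_0>\max_{b\in\cB}d(o,bo)$.

A \emph{threshold of type $i$} is the midpoint $\theta$ of two consecutive eigenvalues of $\lambda$ on $V_i$. Let $\Theta$ be the disjoint union over $i$ of the sets of thresholds of type $i$. Fix $\kappa,\epsilon>0$ such that, whenever $|\lambda'-\lambda|\le2\epsilon$, the vector $\lambda'$ is regular dominant, and $|\chi(\lambda')-\theta|\ge\kappa$ for every weight $\chi$ of $V_i$ and every threshold $\theta$ of type $i$. Then $\chi(\lambda')$ and $\chi(\lambda)$ lie on the same side of $\theta$. Put
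\begin{equation}\label{degree}
k_0:=|\Theta|+1,\qquad h_0:=2+5|W||\Theta|+15k_0,\qquad\text{and fix }\ n>(h_0+1)^{k_0}.
\end{equation}
Fix $Q,Z,\Sigma$ as in Section \ref{tests}, and $R,\Phi$ as in Proposition \ref{flatchains}.

From now on, $c$ and $C$ denote positive constants that may change from line to line. \emph{They depend only on the data fixed so far}, and so do the constants in $O(\cdot)$.

\subsection{Definition of the segments}\label{defseg}

Let $\ell\geq2$ be an even integer. Let $\cG$ be the Cayley graph of a finite quotient of the free group on $\Sigma$, chosen to have girth greater than $10\ell$. Its edges are directed and marked by letters of $\Sigma$. Number the edges arbitrarily by $1,\ldots,m$, and identify each edge with its number. Let $I$ be the set of all edges and vertices of $\cG$.

\begin{lem}\label{generic}
There are flags $\eta^\pm_y\in\Lambda\cap\operatorname{int}O^\pm$, for $y\in I$, with the following properties.
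\begin{description}
\item[{[G1]}] Every flag of the pair $(\eta_x^-,\eta_y^+)$ is opposite to $\eta^+_{y'}$ for all $y'\neq y$, and to $\eta^-_{x'}$ for all $x'\neq x$.
\item[{[G2]}] Let $p,q,p',q'\in\Gamma$. If $(q\eta_x^-,p\eta_y^+)$ and $(q'\eta_{x'}^-,p'\eta_{y'}^+)$ are opposite pairs with a common direction, then $(p,y)=(p',y')$ or $(q,x)=(q',x')$.
\end{description}
\end{lem}
\begin{proof}
The set $\Lambda$ is Zariski dense in the irreducible variety $\cF$. So is each of its non-empty open subsets, because finitely many translates of such a subset cover $\Lambda$. Hence a proper algebraic subset of $\cF^{2|I|}$ meets $\Lambda^{2|I|}$ in a nowhere dense set. By Baire's theorem, it suffices to show that each of the countably many ways of violating [G1] or [G2] confines $\eta$ to a proper algebraic subset. This is clear for [G1].

For [G2], fix $p,q,p',q'$, the indices $x,y,x',y'$, and $w,w',i$. Consider the rational maps
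\[
\Psi(\eta):=\psi_w(q\eta_x^-,p\eta_y^+)^i,\qquad\Psi'(\eta):=\psi_{w'}(q'\eta_{x'}^-,p'\eta_{y'}^+)^i .
\]
Suppose that they agree on the Zariski open set $\Omega$ where both pairs are opposite. We must show that $(p,y)=(p',y')$ or $(q,x)=(q',x')$.

Let $\zeta\in G/P_i$, with stabilizer $P_\zeta$. The opposite pairs on which $\psi_w(\cdot,\cdot)^i$ takes the value $\zeta$ form one $P_\zeta$-orbit, which is Zariski irreducible. Let $S^\pm(\zeta)\subseteq\cF$ be the Zariski closures of its two projections. For $\zeta=wP_i$, we have $S^+(\zeta)=\cF$ only if $P_\zeta\supseteq\overline U$, and $S^-(\zeta)=\cF$ only if $P_\zeta\supseteq U$. These cannot both hold. By symmetry and homogeneity, we may assume that $S^+(\zeta)\neq\cF$ for all $\zeta$. The stabilizer of $S^+(\zeta)$ in $G$ is then a proper subgroup containing the maximal parabolic subgroup $P_\zeta$, so it equals $P_\zeta$.

Now take $\zeta\in\Psi(\Omega)$, and project $\Psi^{-1}(\zeta)\cap\Omega$ to the coordinate $\eta_y^+$. By irreducibility, the Zariski closure of the image is $p^{-1}S^+(\zeta)$. Computed with $\Psi'$, the same closure is $\cF$ if $y'\neq y$, and is $p'^{-1}S'^+(\zeta)$ if $y'=y$, where $S'^+$ is defined using $w'$. Hence $y=y'$ and $S'^+(\zeta)\ne\cF$. Comparing stabilizers gives $p^{-1}\zeta=p'^{-1}\zeta$. Since $\Psi(\Omega)$ is dense, $p'p^{-1}$ acts trivially on $G/P_i$. It therefore centralizes the simple factor of $G$ that acts non-trivially on $G/P_i$, and $p=p'$ by (\ref{faithful}).
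\end{proof}

For $e=1,\ldots,m$ in this order, we now choose a radius $r_e>0$, and then an integer $N_e$ and an element $g_e\in E$ such that:
\begin{description}
\item[{[L1]}] $|\mu(g_e)-N_e\lambda|\le\epsilon N_e$;
\item[{[L2]}] for both signs, the flag $g_e^\pm$ and the set $g_e^{\pm1}O^\pm$ lie in $O^\pm$ and within $r_e$ of $\eta_e^\pm$.
\end{description}
This is possible for any $r_e$, with $N_e$ as large as we wish. Indeed, by minimality there are $h,h'\in E$ with $ha^+$ close to $\eta_e^+$ and $h'^{-1}a^-$ close to $\eta_e^-$. For $g=hg_0^Nh'$ and $N\to\infty$, the difference $\mu(g)-N\lambda$ stays bounded, $g^+\to ha^+$ and $g^-\to h'^{-1}a^-$.

We take $r_{e+1}\le r_e$ and $N_{e+1}\ge2N_e$. Below we impose finitely many further conditions. \emph{Each of them requires $r_e$ to be small, or $N_e$ to be large, in terms of $\cG$, $\eta$ and the choices made before step $e$.} Hence they can all be met.

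\begin{dfn}
Let $\cT$ be the directed graph with vertices $(\gamma,y)$, for $\gamma\in\Gamma$ and $y$ a vertex of $\cG$, and with an edge $(\gamma,e)$ from $(\gamma,y)$ to $(\gamma g_e,y')$ for each edge $e$ of $\cG$ from $y$ to $y'$. The \emph{level} of this edge is $e$. For $v=(\gamma,y)$, put $\gamma_v:=\gamma$ and $o_v:=\gamma o$. A \emph{segment} is a directed path $u$ in $\cT$ of length $|u|\le\ell$.
\end{dfn}

The group $\Gamma$ acts on $\cT$, and $\cT$ covers $\cG$. Thus the balls of radius $4\ell$ in $\cT$ are finite trees, and the edges of a segment have distinct levels. For a segment $u$ from $(\gamma,y)$ to $(\gamma',y')$, put $\xi_u^-:=\gamma\eta_y^-$ and $\xi_u^+:=\gamma'\eta_{y'}^+$. By [L2],
\begin{equation}\label{pingpong}
\gamma_v^{-1}(\xi_u^-,\xi_u^+)\in O^-\times O^+\quad\text{for every vertex $v$ of $u$.}
\end{equation}
In particular, $(\xi_u^-,\xi_u^+)$ is opposite. We write $F_u$ for its flat.

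\subsection{Coincidences between segments}\label{coinc}

Let $v$ be a vertex of a segment $u$, and let $\zeta\in\cD$. We say that $u$ \emph{$\delta$-sees $\zeta$ at $v$} if $\dist(\gamma_v^{-1}\zeta,\gamma_v^{-1}\zeta')\le\delta$ for some direction $\zeta'$ of $F_u$. In the next lemma, $C_1\geq1$ is a constant that will be specified in (\ref{upper}). It depends only on the data fixed before Section \ref{defseg}.

\begin{lem}\label{coincidence}
Let $1\le j<m$. There is $\delta_j>0$, determined by the choices up to step $j$, such that the following holds if $r_{j+1}$ is small enough. If $u$ $\delta_j$-sees a direction $\zeta$ at $v$, if $u'$ $\delta_j$-sees $\zeta$ at $v'$, and if $d(o_v,o_{v'})\le2C_1N_j$, then $u$ and $u'$ have a common vertex.
\end{lem}
\begin{proof}
After a translation, $\gamma_v=1$. Since $\Gamma$ is discrete, $\gamma_{v'}$ lies in a finite set determined by $N_j$.

Follow $u$ forward from $v$ until it ends or the next edge has level greater than $j$. Let $p$ be the $\Gamma$-coordinate of the vertex reached. Let $y\in I$ be the image of this vertex in the first case, and the image of the next edge in the second. Then $(p,y)$ determines the vertex, and $p^{-1}\xi_u^+$ is within $r_{j+1}$ of $\eta_y^+$ by [L2]. Define $(q,x)$ in the same way by going backward, and define $(p',y')$ and $(q',x')$ from $u'$ and $v'$.

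The pairs $(q\eta_x^-,p\eta_y^+)$ and $(q'\eta_{x'}^-,p'\eta_{y'}^+)$ are opposite by [L2]. The elements $p,q,p',q'$ lie in a finite set determined by the choices up to step $j$, and so do the directions of these pairs. If $r_{j+1}$ is small, these directions are close to those of $F_u$ and $F_{u'}$. If $\delta_j$ is also small, then a direction of the first pair and a direction of the second are closer than any two distinct points of that finite set. They are therefore equal, and [G2] gives a common vertex.
\end{proof}

\subsection{Labels}\label{labels}

Let $z\in X$, and let $\theta$ be a threshold of type $i$. For an edge $(\gamma,e)$ of $\cT$, write $\gamma^{-1}z=go$ with $g\in G$. We call the edge \emph{$\theta$-early for $z$} if
\[
\log\|g\|_i-\log\|g_e^{-1}g\|_i>\theta N_e .
\]
This notion is $\Gamma$-invariant. When studying one segment $u$, we may therefore translate it so that $\gamma_v\in G$ for all its vertices $v$. We do so, and number the vertices $t=0,\ldots,|u|$. Let $e(t)$ be the level of the edge from $t-1$ to $t$, and put $s_t:=N_{e(1)}+\cdots+N_{e(t)}$.

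Write $(\xi_u^-,\xi_u^+)=h(w_0P,P)$. By (\ref{pingpong}),
\begin{equation}\label{onflat}
\gamma_t=h\exp(H_t)\,b_t\quad\text{with }H_t\in\fa,\ b_t\in\cB .
\end{equation}
In particular, the points $o_t$ lie in the open $R_0$-neighborhood of $F_u$. Apply $g_{e(t)}=b_{t-1}^{-1}\exp(H_t-H_{t-1})b_t$ to the vector $b_t^{-1}\be_i$. Since $b_t^{-1}P\in O^+$, (\ref{expansion}) gives $\chi_i(H_t-H_{t-1})=\chi_i(\mu(g_{e(t)}))+O(1)$ for all $i$. Let $H:\R\to\fa$ be the piecewise affine path with $H(s_t)=H_t$ and with velocity $\lambda$ outside $[0,s_{|u|}]$. If $N_1$ is large, then by [L1] its velocity is everywhere within $2\epsilon$ of $\lambda$.

Let $\theta$ have type $i$. Let $\pr_\theta^+$ (resp., $\pr_\theta^-$) be the orthogonal projection of $V_i$ onto the sum of the eigenspaces of $\lambda$ with eigenvalue above (resp., below) $\theta$. Let $Y$ be either an element of $G$, acting on $V_i$, or a non-zero vector of $V_i$. Put
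\[
Y(s):=\exp(-H(s))h^{-1}Y,\qquad f_\theta(Y,s):=\log\|\pr_\theta^+Y(s)\|-\log\|\pr_\theta^-Y(s)\| .
\]
When they are finite, the first logarithm decreases at a rate in $[\theta+\kappa,C]$, and the second at a rate in $[-C,\theta-\kappa]$. Hence $f_\theta(Y,\cdot)$ decreases at a rate in $[2\kappa,C]$. Its zero $\tau_\theta(Y)$ is called a \emph{crossing time}. If $f_\theta(Y,\cdot)\equiv\pm\infty$, we put $\tau_\theta(Y):=\pm\infty$. For $z=go$, put $\tau_\theta(z):=\tau_\theta(g)$. For a flag $\xi$, let $\tau_\theta(\xi)$ be the crossing time of a vector spanning $\xi^i$.

\begin{lem}\label{labellemma}
Let $N_1$ be large, $z\in X$ and $\theta\in\Theta$. The edges of $u$ that are $\theta$-early for $z$ form an initial subpath. Let $t_\theta(z)$ be its last vertex. Then, for every vertex $t$ of $u$:
\begin{itemize}
\item[(a)] if $t<t_\theta(z)$, then $\tau_\theta(z)>s_t+cN_{e(t+1)}$; if $t>t_\theta(z)$, then $\tau_\theta(z)<s_t-cN_{e(t)}$;
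\item[(b)] $|\tau_\theta(z)-s_t|\le C(d(o_t,z)+1)$;
\item[(c)] $t_\theta(o_t)=t$.
\end{itemize}
\end{lem}
\begin{proof}
Write $z=go$. By (\ref{onflat}), $\log\|\gamma_t^{-1}g\|_i=\max_\pm\log\|\pr_\theta^\pm g(s_t)\|+O(1)$. As a function of $s$, this maximum is $C$-Lipschitz. It decreases at a rate at least $\theta+\kappa$ before $\tau_\theta(z)$, and at a rate at most $\theta-\kappa$ after it. So for small $c$ and large $N_1$, the edge from $t-1$ to $t$ is $\theta$-early if $\tau_\theta(z)\ge s_t-cN_{e(t)}$, and is not $\theta$-early if $\tau_\theta(z)\le s_{t-1}+cN_{e(t)}$. This gives the first assertion and (a).

The logarithms of all singular values of $g(s_t)$ are $O(d(o_t,z)+1)$. Hence so is $f_\theta(g,s_t)$, which gives (b). Finally, (c) follows from (a) and (b).
\end{proof}

\begin{dfn}
The \emph{marker} of $z$ on $u$ is the initial vertex of the edge of highest level between $\min_\theta t_\theta(z)$ and $\max_\theta t_\theta(z)$. If these two vertices coincide, it is their common value. The \emph{label set} $\Lab_u(z)$ consists of the marker and the vertices $t_\theta(z)$, $\theta\in\Theta$. It has at most $k_0$ elements.
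\end{dfn}

\begin{lem}\label{seeing}
For every $\delta>0$ there is $T(\delta)$, depending otherwise only on the data fixed before Section \ref{defseg}, such that the following holds for every vertex $t$ of $u$ and every $i$.
\begin{itemize}
\item[(a)] If $\xi\in\cF$ and $|\tau_\theta(\xi)-s_t|\ge T(\delta)$ for all $\theta$ of type $i$, then $u$ $\delta$-sees $\xi^i$ at $t$.
\item[(b)] If $z=\gamma_tk\exp(H')o$ with $k\in K$, $H'\in\fa^+$, and $|\tau_\theta(z)-s_t|\ge T(\delta)$ for all $\theta$ of type $i$, then $u$ $\delta$-sees $\gamma_tkP_i$ at $t$.
\end{itemize}
\end{lem}
\begin{proof}
Let $Y$ be a vector spanning $\xi^i$ in case (a), and let $Y=\gamma_tk\exp(H')$ in case (b). With $T=T(\delta)$, we have $|f_\theta(Y,s_t)|\ge2\kappa T$ for all $\theta$ of type $i$. So there is an eigenspace $V'$ of $\lambda$ such that the component of $Y(s_t)$ orthogonal to $V'$ has norm at most $2e^{-2\kappa T}\|Y(s_t)\|$. In case (b) we have $\|Y(s_t)\be_i\|\ge c\|Y(s_t)\|$ by (\ref{onflat}). In both cases, if $\zeta$ is the direction in question, then the line $\exp(-H_t)h^{-1}\zeta\in G/P_i$ makes an angle $O(e^{-2\kappa T})$ with $V'$.

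A point of $G/P_i$ contained in $V'$ is fixed by $\exp(\R\lambda)$. Since $\lambda$ is regular, it is one of the $wP_i$. By compactness, $\exp(-H_t)h^{-1}\zeta$ is as close as we wish to some $wP_i$ when $T$ is large. Applying $b_t^{-1}$, we see that $\gamma_t^{-1}\zeta$ is close to $\gamma_t^{-1}hwP_i$.
\end{proof}

Call an edge of $\cT$ \emph{forward for $z$} if it is $\theta$-early for $z$ for some $\theta$, and \emph{backward for $z$} if it fails to be $\theta$-early for some $\theta$. An edge can be both. By Lemma \ref{labellemma}, if the last edge of a segment is forward (resp., the first edge is backward) for $z$, then all its edges are. If the last edge is not forward (resp., the first edge is not backward), then deleting it does not change $\Lab_u(z)$.

\begin{lem}\label{nobranch}
Let $r_1$ be small and $N_1$ large. Let $v$ be a vertex of $u$ different from all $t_\theta(z)$. Then an edge outside $u$ that starts (resp., ends) at $v$ is not forward (resp., not backward) for $z$.
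\end{lem}
\begin{proof}
We may assume that $\gamma_v=1$. Write $z=go$ with $g=k\exp(H')$, $H'\in\fa^+$. Let $x$ (resp., $y$) be the image in $I$ of the edge of $u$ before (resp., after) $v$, or of $v$ itself if there is no such edge. Then $(\xi_u^-,\xi_u^+)$ is within $r_1$ of $(\eta_x^-,\eta_y^+)$. By Lemma \ref{labellemma}(a), all crossing times of $z$ are at distance at least $cN_1$ from $s_v$. By Lemma \ref{seeing}(b), each line $kP_i$ is therefore as close as we wish to a direction of $(\eta_x^-,\eta_y^+)$.

Consider an edge outside $u$ that starts at $v$. Its level $e$ is different from $y$, and $(g_e^{-1})^-=g_e^+$ is within $r_1$ of $\eta_e^+$. By [G1] and (\ref{expansion}), we get $\|g_e^{-1}k\be_i\|\ge c_\eta\|g_e^{-1}\|_i$, with $c_\eta>0$ depending only on $\eta$. Hence, for every $\theta$ of type $i$,
\[
\log\|g\|_i-\log\|g_e^{-1}g\|_i\le-\log\|g_e^{-1}\|_i-\log c_\eta\le(\theta-\kappa)N_e-\log c_\eta<\theta N_e .
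\]
Similarly, an edge outside $u$ that ends at $v$ has level $e\neq x$, and $\log\|g_eg\|_i-\log\|g\|_i\ge(\theta+\kappa)N_e+\log c_\eta>\theta N_e$.
\end{proof}

\begin{cor}\label{leaves}
Let $z\in X$, and let $v$ be a vertex of $\cT$. The union of the segments that start (resp., end) at $v$ and have all their edges forward (resp., backward) for $z$ is a tree rooted at $v$ with at most $|\Sigma|^{|\Theta|}$ leaves.
\end{cor}
\begin{proof}
By Lemma \ref{nobranch}, a path from the root to a leaf contains at most $|\Theta|$ branching vertices, and each has at most $|\Sigma|$ children.
\end{proof}

\subsection{Points near a flat}\label{nearflat}

Let $F$ be a flat and $u$ a segment. Let $B(u,F)$ consist of the two ends of $u$, and of the interior vertices $t$ such that $[s_{t-1}-N_1,s_{t+1}+N_1]$ contains $\tau_\theta(\xi)$ for some $\theta\in\Theta$ and some flag $\xi$ of $F$. A real number lies in at most $5$ of these intervals, so
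\begin{equation}\label{badset}
|B(u,F)|\le2+5|W||\Theta| .
\end{equation}

\begin{lem}\label{free}
Let $N_1$ be large. Suppose that $d(z,F)<R$ and $\Lab_u(z)\cap B(u,F)=\emptyset$. Let $t$ be a vertex of $u$ with $D:=d(o_t,z)\ge C$. Then there are an index $i$ and a flag $\xi$ of $F$ such that
\[
|\tau_\theta(z)-s_t|\ge cD\quad\text{and}\quad|\tau_\theta(\xi)-s_t|\ge cD\quad\text{for all $\theta$ of type $i$.}
\]
\end{lem}
\begin{proof}
Each $t'=t_\theta(z)$ is an interior vertex, and $s_{t'-1}<\tau_\theta(z)<s_{t'+1}$ by Lemma \ref{labellemma}(a). Hence
\begin{equation}\label{apart}
|\tau_\theta(z)-\tau_\theta(\xi)|>N_1\quad\text{for all $\theta\in\Theta$ and all flags $\xi$ of $F$.}
\end{equation}
Apply Lemma \ref{sector} to the flat $\exp(-H_t)h^{-1}F$. We can then write $z=go$ with $g(s_t)=k\exp(H')b$, where $k\in K$, $H'\in\fa^+$, $d(o,bo)\le R+R_1$, and $\xi:=h\exp(H_t)kP$ is a flag of $F$. Since $d(o,\exp(H')o)\ge D-C$, some $i$ satisfies $\alpha_i(H')\ge cD$.

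Let $Y:=h\exp(H_t)k\be_i$, a vector spanning $\xi^i$. Then
\[
g(s)=\exp(H_t-H(s))\,k\exp(H')\,b,\qquad Y(s)=\exp(H_t-H(s))\,k\be_i ,
\]
and the operators $\exp(\pm(H_t-H(s)))$ have norm at most $e^{C|s-s_t|}$. By (\ref{rankone}), there is a number $A_0>0$, independent of $s$, such that
\[
A_0\|\pr_\theta^\pm g(s)\|=\|\pr_\theta^\pm Y(s)\|+O\big(e^{C|s-s_t|-\alpha_i(H')}\|Y(s)\|\big)
\]
for all $\theta$ of type $i$. Suppose that $|s-s_t|\le cD$, with $c$ small and $D$ large. Then the error term is at most $\|Y(s)\|/100$. So if one of $f_\theta(g,s)$ and $f_\theta(Y,s)$ vanishes, the other is at most $1$ in absolute value. This gives $|\tau_\theta(z)-\tau_\theta(\xi)|\le1/(2\kappa)$, which contradicts (\ref{apart}).
\end{proof}

\section{Construction of bounded cocycles}

We can now prove the main theorem. Section \ref{onesegment} attaches a cocycle to each segment and shows that, on an $R$-flat tuple, only segments through boundedly many vertices contribute. Section \ref{sum} sums these cocycles and produces a test system. Section \ref{endofproof} removes the assumptions made on $\Gamma$ in Section \ref{segments}.

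\subsection{Cocycles attached to segments-I}\label{onesegment}

Let $u$ be a segment and $Y\subseteq X$ a non-empty finite set. A \emph{transversal} of $Y$ is a set of at most $h_0$ vertices of $u$ that meets $\Lab_u(z)$ for every $z\in Y$. We call $u$ \emph{active} for $Y$ if $Y$ has no transversal. If $u$ is active, let $p_u(Y)$ be the first vertex of $\bigcup_{z\in Y}\Lab_u(z)$. Otherwise, let $p_u(Y)$ be the first vertex that belongs to some inclusion-minimal transversal. In both cases, $p_u(Y)\in\bigcup_{z\in Y}\Lab_u(z)$.

For a vertex $t$ of $u$, let $q_t\in Q$ be the image of the word of $\Sigma^*$ read along $u$ from $0$ to $t$. Put $\vol_u(t_0,\ldots,t_n):=\vol(q_{t_0},\ldots,q_{t_n})$, and define
\[
\beta_u(z_1,\ldots,z_n):=\sum_{\sigma}\sgn(\sigma)\,\vol_u\big(0,\,p_u\{z_{\sigma(1)}\},\,p_u\{z_{\sigma(1)},z_{\sigma(2)}\},\ldots,\,p_u\{z_{\sigma(1)},\ldots,z_{\sigma(n)}\}\big),
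\]
where $\sigma$ runs over all permutations of the indices. Put $\omega_u:=d\beta_u$. Barycentric subdivision is a chain map, and $\vol_u(0,\cdot)$ is a primitive of $\vol_u$. Therefore
\begin{equation}\label{omegau}
\omega_u(z_0,\ldots,z_n)=\sum_{\sigma}\sgn(\sigma)\,\vol_u\big(p_u\{z_{\sigma(0)}\},\ldots,\,p_u\{z_{\sigma(0)},\ldots,z_{\sigma(n)}\}\big).
\end{equation}
Both $\beta_u$ and $\omega_u$ are bounded by $C$, and they depend $\Gamma$-equivariantly on $u$. By the $Q$-invariance of $\vol$, the value (\ref{omegau}) is unchanged if $u$ is replaced by a subsegment on which the $z_a$ have the same label sets.

\begin{lem}\label{inactive}
If $u$ is not active for $Y$, then $\beta_u$ and $\omega_u$ vanish on all tuples with entries in $Y$.
\end{lem}
\begin{proof}
List the labels of a point $z$ as a vector in $\R^{k_0}$. For $\emptyset\neq Y'\subseteq Y$, let $\mathcal P(Y')$ be the space of polynomials in $T_1,\ldots,T_{k_0}$, of degree at most $h_0$ in each variable, that vanish at the label vectors of all points of $Y'$. A set $B$ of at most $h_0$ vertices is a transversal of $Y'$ if and only if $\prod_{t\in B}\prod_a(T_a-t)\in\mathcal P(Y')$. Since $Y$ has a transversal, $\mathcal P(Y')$ is non-zero and determines $p_u(Y')$.

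Along an increasing chain of subsets $Y'$, these spaces decrease, and their dimension is at most $(h_0+1)^{k_0}$. By (\ref{degree}), $p_u$ takes fewer than $n$ values on the chain. As $\vol$ is alternating, every term in the two sums vanishes.
\end{proof}

\begin{pro}\label{pinning}
Let $Y$ be a finite subset of the open $R$-neighborhood of a flat $F$, and let $u$ be active for $Y$. Then there are $z_1,z_2\in Y$, a direction $\zeta$ of $F$, a vertex $v$ of $u$ and an index $1<j<m$ such that:
\begin{itemize}
\item[(a)] $2C_1N_{j-1}<d(z_1,z_2)\le2C_1N_j$;
\item[(b)] $d(o_v,z_1)\le C_1N_j$;
\item[(c)] $u$ $\delta_j$-sees $\zeta$ at $v$.
\end{itemize}
\end{pro}
\begin{proof}
Choose a maximal subset of $Y$ whose label sets are pairwise disjoint and disjoint from $B(u,F)$. The union of these label sets with $B(u,F)$ meets $\Lab_u(z)$ for all $z\in Y$, so it has more than $h_0$ elements. By (\ref{degree}) and (\ref{badset}), the subset has at least $16$ points. Let $Y_0$ consist of $16$ of them.

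Define \emph{clusters} recursively: $u$ is a cluster, and deleting the edge of highest level from a cluster splits it into two clusters. An edge of $u$ adjacent to a cluster has higher level than all edges of that cluster. Let $\#\cC$ be the number of $z\in Y_0$ with $\Lab_u(z)\subseteq\cC$. If $\cC$ is a single vertex, then $\#\cC\le1$. If $\cC$ splits into $\cC'$ and $\cC''$, then
\[
\#\cC\le\#\cC'+\#\cC''+1 ,
\]
because a label set in $\cC$ that meets both halves contains the initial vertex of the deleted edge, as its marker.

Let $\cC_2$ be a minimal cluster with $\#\cC_2\ge8$, and let $\cC_1\subseteq\cC_2$ be a minimal cluster with $\#\cC_1\ge3$. Then $\#\cC_2\le15$ and $\#\cC_1\le5$. At most two of our label sets contain an end vertex of a given cluster. So we can find $z_1,z_2,z_3\in Y_0$ such that, for $a=1,2$,
\[
\Lab_u(z_a)\text{ lies in $\cC_a$ and avoids its two ends,}\qquad\Lab_u(z_{a+1})\not\subseteq\cC_a .
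\]

Let $v$ be a vertex of $\cC_1$, and let $j_a$ be the highest level of an edge of $\cC_a$. Then $j_1\le j_2<m$, since $\cC_2\ne u$. The parameters $s_t$, for $t\in\cC_a$, span an interval of length at most $2N_{j_a}$. By Lemma \ref{labellemma}(a), all crossing times of $z_a$ lie in this interval. Lemma \ref{free} then gives a constant $C_1\ge1$ with
\begin{equation}\label{upper}
d(o_v,z_a)\le C_1N_{j_a}\qquad(a=1,2).
\end{equation}
On the other hand, some $t_\theta(z_{a+1})$ lies outside $\cC_a$. Lemma \ref{labellemma}(a), applied at an end of $\cC_a$, gives $|\tau_\theta(z_{a+1})-s_v|\ge cN_{j_a+1}$. By Lemma \ref{labellemma}(b),
\begin{equation}\label{lower}
d(o_v,z_{a+1})\ge cN_{j_a+1}\qquad(a=1,2).
\end{equation}
If all ratios $N_{e+1}/N_e$ are large, then (\ref{upper}) and (\ref{lower}) yield $2C_1N_{j_1}<d(z_1,z_2)\le2C_1N_{j_2}$. Thus (a) defines an index $j$ with $j_1<j\le j_2$, and (b) follows from (\ref{upper}).

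Finally, apply Lemma \ref{free} to $z_3$. By (\ref{lower}), there are an index $i$ and a flag $\xi$ of $F$ with $|\tau_\theta(\xi)-s_v|\ge cN_{j+1}$ for all $\theta$ of type $i$. We require that $cN_{e+1}\ge T(\delta_e)$ for all $e<m$. Then Lemma \ref{seeing}(a) gives (c), with $\zeta=\xi^i$.
\end{proof}

\begin{cor}\label{fewvertices}
Let $Y\subseteq X$ be $R$-flat, with $|Y|\le n+1$.
\begin{itemize}
\item[(a)] There is a set $S(Y)$ of at most $C$ vertices of $\cT$ that meets every segment active for $Y$.
\item[(b)] If $Y\subseteq\{o_v:v\in u_0\}$ for a segment $u_0$, then every segment active for $Y$ meets $u_0$.
\end{itemize}
\end{cor}
\begin{proof}
Fix a flat $F$ whose $R$-neighborhood contains $Y$. Sort the active segments according to a choice of the triple $(z_1,z_2,\zeta)$ in Proposition \ref{pinning}. There are at most $C$ triples, and the triple determines $j$. By Lemma \ref{coincidence}, two segments with the same triple meet. The segments with a given triple thus lie in a ball of radius $2\ell$, which is a finite tree, and they have a common vertex by Helly's theorem for trees. This proves (a).

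For (b), take $F=F_{u_0}$. Then $z_1=o_{v'}$ for a vertex $v'$ of $u_0$, and $u_0$ $0$-sees $\zeta$ at $v'$. Lemma \ref{coincidence} applies again.
\end{proof}

\subsection{Cocycles attached to segments-II}\label{sum}

For a segment $u$ with $|u|\ge2$, let ${}'u$, $u'$ and ${}'u'$ be obtained by deleting the first edge, the last edge, and both. Put $\Delta\beta_u:=\beta_u-\beta_{{}'u}-\beta_{u'}+\beta_{{}'u'}$, and define $\Delta\omega_u$ likewise. Let $\phi:\R\to[0,1]$ be equal to $1$ on $(-\infty,\ell/2]$, equal to $0$ on $[\ell,\infty)$, and affine in between. On $R$-flat tuples, define
\[
\beta:=\sum_{|u|\ge2}\phi(|u|)\,\Delta\beta_u,\qquad\omega:=d\beta=\sum_{|u|\ge2}\phi(|u|)\,\Delta\omega_u .
\]
By Lemma \ref{inactive} and Corollary \ref{fewvertices}(a), the number of non-zero terms at a given tuple is bounded in terms of $\ell$. Thus $\beta$ is well defined, $\Gamma$-invariant and bounded. The point is that the bound for $\omega$ does not depend on $\ell$.

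\begin{pro}\label{uniform}
\begin{itemize}
\item[(a)] $|\omega(z)|\le C$ for every $R$-flat tuple $z=(z_0,\ldots,z_n)$.
\item[(b)] If $v_0,\ldots,v_n$ are vertices of a segment $u_0$ with $|u_0|\le\ell/2$, then
\[
\omega(o_{v_0},\ldots,o_{v_n})=\vol_{u_0}(v_0,\ldots,v_n).
\]
\item[(c)] There is an interval $J=[cN_1,CN_m]$ with the following two properties. If $\omega(z)\neq0$, then $d(z_a,z_b)\in J$ for some $a,b$. If $v\ne v'$ lie on one segment, then $d(o_v,o_{v'})\in J$.
\end{itemize}
\end{pro}
\begin{proof}
\textbf{Proof of (a).} Put $S:=S(\{z_0,\ldots,z_n\})$. Suppose that $\Delta\omega_u(z)\neq0$. Then $u$ has an active subsegment, so it meets $S$. If the last edge of $u$ were forward for none of the $z_a$, we would have $\omega_u(z)=\omega_{u'}(z)$ and $\omega_{{}'u}(z)=\omega_{{}'u'}(z)$, hence $\Delta\omega_u(z)=0$. So all edges of $u$ are forward for one of the $z_a$. Similarly, they are all backward for one of the $z_a$.

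For $v\in S$, let $T_v^+$ be the union of the segments that start at $v$ and are forward for one of the $z_a$. Let $T_v^-$ be the union of the segments that end at $v$, are backward for one of the $z_a$, and meet $S$ only at $v$. By Corollary \ref{leaves}, these trees have at most $C$ leaves. Sort the segments $u$ by their first vertex $v$ in $S$. Then $\omega(z)$ is the sum of the terms $\phi(|u|)\Delta\omega_u(z)$ over all $v\in S$ and all directed paths $u$ that run through $v$ from a vertex of $T_v^-$ to a vertex of $T_v^+$. Here paths of length less than $2$ or at least $\ell$ contribute $0$.

Partition the vertex set of each $T_v^\pm$ into at most $C$ directed paths. It is enough to bound the part of the sum in which $u$ starts in one piece $I^-$ and ends in one piece $I^+$. These pieces lie on a single directed path through $v$, whose vertices we number consecutively. Put $\Omega(a,b):=\omega_{[a,b]}(z)$ if $2\le b-a\le\ell$, and $\Omega(a,b):=0$ otherwise. Since $\omega_u=0$ for $|u|\leq1$, the part in question is
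\[
\sum_{a\in I^-,\ b\in I^+}\phi(b-a)\big(\Omega(a,b)-\Omega(a+1,b)-\Omega(a,b-1)+\Omega(a+1,b-1)\big).
\]
By summation by parts, it is at most $\sup|\Omega|$ times the $\ell^1$-norm of the mixed second difference of the function $(a,b)\mapsto1_{I^-}(a)1_{I^+}(b)\phi(b-a)$. The four corners contribute at most $4$ to this norm. The four sides contribute at most $4$, because $\phi$ is monotone. In the interior, the mixed difference vanishes off the two diagonals $b-a=\ell/2$ and $b-a=\ell$, where it has absolute value $2/\ell$. Each diagonal has at most $\ell+1$ points, so the interior contributes at most $8$. This proves (a).

\textbf{Proof of (b).} Put $z_a:=o_{v_a}$, and suppose that $\Delta\omega_u(z)\ne0$. By Corollary \ref{fewvertices}(b), $u\cap u_0$ is a non-empty subpath. Suppose that $u$ continues after the last vertex $v$ of this subpath. Its next edge is not forward for any $z_a$. Indeed, if $v_a=v$, this is Lemma \ref{labellemma}(c) for $u$. If $v_a\ne v$, it follows from Lemma \ref{labellemma}(c) and Lemma \ref{nobranch} for $u_0$. This contradicts the first paragraph of the proof of (a). The same argument applies at the other end, so $u\subseteq u_0$.

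For these $u$ we have $\phi(|u|)=1$, and the sum telescopes to $\omega_{u_0}(z)$. Since $\Lab_{u_0}(z_a)=\{v_a\}$, the map $p_{u_0}$ selects one of the $v_a$ belonging to each subset. If two of the $v_a$ coincide, both sides of (b) vanish. Otherwise, exactly one $\sigma$ in (\ref{omegau}) gives $n+1$ distinct vertices: $\sigma(n)$ is the index selected from the whole tuple, $\sigma(n-1)$ is the index selected from the rest, and so on. Its term is $\sgn(\sigma)\vol_{u_0}(v_{\sigma(0)},\ldots,v_{\sigma(n)})=\vol_{u_0}(v_0,\ldots,v_n)$.

\textbf{Proof of (c).} The first property follows from Proposition \ref{pinning}(a). The second follows from (\ref{onflat}), because $|H_t-H_{t'}|$ is comparable to $|s_t-s_{t'}|\in[N_1,2N_m]$.
\end{proof}

\begin{thm}\label{irreducible}
Let $\Gamma$, $E$ and $n$ be as in Section \ref{segments}. Then $(\Gamma,E)$ admits a test system of degree $n$.
\end{thm}
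\begin{proof}
We treat $\nu=1,2,\ldots$ in turn. Take $\widetilde Z$ from Proposition \ref{approx} with $\varepsilon=2^{-\nu}$. Choose $\ell$ such that the word $s_1\cdots s_n$ has length at most $\ell/2$ for every symbol $[s_1|\cdots|s_n]$ occurring in $\widetilde Z$. Carry out the construction above with this $\ell$, and call the results $\beta_\nu$, $\omega_\nu$, $J_\nu$. We take $N_1$ so large that $J_\nu$ lies to the right of all earlier intervals.

Put $b_\nu:=\beta_\nu\circ\Phi$, so that $db_\nu=\omega_\nu\circ\Phi$. By Lemma \ref{inactive}, $b_\nu(1,\ldots,1)=0$. By Proposition \ref{uniform}(c), at most $\binom{n+1}2$ of the $\omega_\nu$ are non-zero on a given $R$-flat tuple. So [T1] follows from Propositions \ref{uniform}(a) and \ref{flatchains}.

Let $F_\nu$ be the free group on the edges of $\cG$, and put $\rho_\nu(e):=g_e$. Given a symbol $[s_1|\cdots|s_q]$ and a vertex $y$ of $\cG$, the path from $y$ that reads $s_1\cdots s_q$ splits into $q$ pieces, which define a symbol of $B_q(F_\nu)$. Each word permutes the vertices of $\cG$, so averaging over $y$ gives a chain map $B_\bullet(\Sigma^*)\to B_\bullet(F_\nu)$ of norm $1$. Let $Z_\nu$ be the image of $\widetilde Z$. Then [T2] holds.

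The tuples of $\rho_\nu Z_\nu$, applied to $o$, have the form $(o_{v_0},\ldots,o_{v_n})$ of Proposition \ref{uniform}(b). They are $R_0$-flat, so $\Phi$ does not modify them. Hence $\langle db_\nu,\rho_\nu Z_\nu\rangle=\langle\vol,Z\rangle=1$. Their non-zero mutual distances lie in $J_\nu$, so $\omega_{\nu'}$ vanishes on them for $\nu'\neq\nu$. This gives [T3].
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{endofproof}

\textbf{Reduction to a Zariski dense group.} We use the generalization of Auslander's theorem due to Breuillard and Gelander \cite[Section 1.2]{BG}: if a subgroup of a locally compact group contains a relatively open subgroup that is amenable as an abstract group, then so does its image in the quotient by a closed amenable normal subgroup.

Let $\mathfrak s$ be the quotient of $\mathrm{Lie}(\bL)$ by its radical. Let $\mathbf H$ be the Zariski closure of the image of $\Gamma$ in $\Aut(\mathfrak s)$, and let $\fg$ be the largest semisimple quotient of $\mathrm{Lie}(\mathbf H)$ without compact factors. Both maps $\bL\to\Aut(\mathfrak s)$ and $\mathbf H\to\Aut(\fg)$ have amenable kernel and open image. If $\fg=0$, then $\Gamma$ is a discrete subgroup of a closed amenable subgroup of $\bL$, hence amenable. So $\fg\neq0$. Let $G$ be its adjoint group.

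The image $\overline\Gamma$ of $\Gamma$ in $\Aut(G)$ meets $G$ in a Zariski dense subgroup. By the theorem just quoted, applied twice, $\overline\Gamma$ has a relatively open amenable subgroup, which is virtually solvable by \cite{Tits}. The Lie algebra of the closure of $\overline\Gamma$ is therefore solvable. It is an ideal of $\fg$ by Zariski density, so it is zero, and $\overline\Gamma$ is discrete. By Lemma \ref{testlemma}, it suffices to find a test system for $\overline\Gamma$. We may thus assume that $\Gamma\subseteq\Aut(G)$ is discrete and that $\Gamma_0:=\Gamma\cap G$ is Zariski dense.

\medskip
\textbf{Reduction to (\ref{faithful}).} For a simple factor $G'$ of $G$, let $D(G')$ be the kernel of the projection $\Gamma_0\to G'$. Let $D$ be minimal among these kernels. Let $G_1$ be the product of the simple factors $G'$ with $D(G')=D$, and put $E:=\Gamma_0\cap G_1$.

The group $E$ is the intersection, in $\Gamma_0$, of the kernels $D(G')\ne D$, and none of these is contained in $D$. The group $\Gamma_0/D$ is Zariski dense in a simple adjoint group, so two of its non-trivial normal subgroups never commute. Taking iterated commutators shows that $E\not\subseteq D$. Hence $E$ projects non-trivially to every simple factor of $G_1$. Its Zariski closure is normal, so $E$ is Zariski dense in $G_1$.

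Let $\Gamma_1\supseteq\Gamma_0$ be the normalizer of $G_1$ in $\Gamma$, and let $\pi:\Gamma_1\to\Aut(G_1)$ be the restriction map. The normalizer of the discrete Zariski dense group $E$ in $\Aut(G_1)$ is discrete, because its identity component centralizes $E$. So $\pi(\Gamma_1)$ is discrete. Next, let $Z'$ be the centralizer in $\pi(\Gamma_1)$ of a simple factor of $G_1$. The groups $Z'$ and $\pi(\Gamma_0)$ normalize each other, and they intersect in $\pi(D)=1$. Hence they commute, and $Z'=1$ by Zariski density. Thus $\pi(\Gamma_1)$ satisfies (\ref{faithful}).

Theorem \ref{irreducible} now gives a test system $(b_\nu,F_\nu,\rho_\nu,Z_\nu)$ for $(\pi(\Gamma_1),E)$ in every degree $n$ satisfying (\ref{degree}) for $G_1$. We have $\dim G_1\le\dim\bL$, so there are finitely many possible $G_1$, and $|\Theta|\le\sum_i\dim V_i$. Hence (\ref{degree}) holds for all $n\geq n_0$, with $n_0$ depending only on $\dim\bL$.

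\medskip
\textbf{Transfer to $\Gamma$.} Let $\mathcal S\ni1$ be a set of representatives of the finite set $\Gamma_1\backslash\Gamma$. Extend $\pi$ to $\Gamma$ by $\pi(\gamma s):=\pi(\gamma)$ for $\gamma\in\Gamma_1$ and $s\in\mathcal S$, and put
\[
b'_\nu(\gamma_1,\ldots,\gamma_n):=\sum_{s\in\mathcal S}b_\nu\big(\pi(s\gamma_1),\ldots,\pi(s\gamma_n)\big).
\]
These functions are bounded and $\Gamma$-invariant, vanish at $(1,\ldots,1)$, and satisfy [T1]. For $s\neq1$, the group $sG_1s^{-1}$ is the product of the simple factors with kernel $sDs^{-1}\ne D$, so it centralizes $G_1$. Hence $\pi(s\gamma)=\pi(s\gamma s^{-1})=1$ for all $\gamma\in E$. Therefore $b'_\nu=b_\nu$ on $E^n$, and $(b_\nu',F_\nu,\rho_\nu,Z_\nu)$ is a test system for $(\Gamma,E)$. By Lemma \ref{testlemma}, Theorem \ref{main} follows. \qed

\section{Further expectations}\label{further}

We have made no attempt to optimize (\ref{degree}). By \cite{BM}, one cannot take $n_0=2$ in general. We also leave the following question open.

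\begin{ques}
Is every finitely generated boundedly acyclic linear group virtually solvable?
\end{ques}

After specialization, this concerns discrete subgroups of products of simple groups over local fields. Over a non-archimedean field, an unbounded Zariski dense subgroup need not contain a loxodromic element \cite[Section 3]{Benoist}. Our proof uses the regularity of $\lambda$ in an essential way in Lemma \ref{seeing}, so such groups require a further idea.

\section{Appendix}

\subsection*{Proof of Proposition \ref{approx}}

The argument is that of Monod and Zhou \cite[Theorems 2.1 and 3.1]{MZ}, who treat surjections of groups. We check that it applies to the monoid $\Sigma^*$.

For means $\mathsf m,\mathsf m'$ on $\Sigma^*$, put $(\mathsf m*\mathsf m')(f):=\int\big(\int f(ss')\,d\mathsf m'(s')\big)\,d\mathsf m(s)$. This product is associative, affine in each variable, and weak-$*$ continuous in $\mathsf m$. For $q\in Q$, let $\cM_q$ be the non-empty compact convex set of means supported on the fiber over $q$. Then $\cM_q*\cM_{q'}\subseteq\cM_{qq'}$.

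By Zorn's lemma, $\cM_1$ has a minimal non-empty closed convex left ideal $\mathcal I$. For $\mathsf b\in\mathcal I$, the continuous affine map $\mathsf m\mapsto\mathsf m*\mathsf b$ has a fixed point in $\mathcal I$, by the Markov--Kakutani theorem. Its fixed points form a closed convex left ideal, so it is the identity on $\mathcal I$. Fix $\mathsf p\in\mathcal I$. Then $\mathsf p*\mathsf m*\mathsf p=\mathsf p$ for all $\mathsf m\in\cM_1$.

If $\mathsf m,\mathsf m'\in\mathsf p*\cM_q*\mathsf p$ and $\mathsf m''\in\mathsf p*\cM_{q^{-1}}*\mathsf p$, it follows that $\mathsf m=\mathsf m*\mathsf m''*\mathsf m'=\mathsf m'$. So $\mathsf p*\cM_q*\mathsf p$ consists of a single mean $\sigma(q)$, and $\sigma(q)*\sigma(q')=\sigma(qq')$.

Send a symbol $[q_1|\cdots|q_k]$ to the mean
\[
f\longmapsto\int\cdots\int f(s_1,\ldots,s_k)\,d\sigma(q_k)(s_k)\cdots d\sigma(q_1)(s_1)
\]
on $(\Sigma^*)^k$, where $s_1$ is the outermost variable. Merging two adjacent variables convolves the corresponding means, and forgetting the first or the last variable omits its mean. We thus obtain a chain map from $B_\bullet(Q)$ to the bidual of $B_\bullet(\Sigma^*)$. In particular, the image $Z^{**}$ of $Z$ is a cycle.

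Let $\mathcal K\subseteq B_n(\Sigma^*)$ be the convex set of chains obtained from $Z$ by replacing each symbol with a finitely supported probability measure on its fiber. Every element of $\mathcal K$ maps to $Z$ and has norm at most $\|Z\|$. Finitely supported probability measures are weak-$*$ dense in the means, so $Z^{**}$ lies in the weak-$*$ closure of $\mathcal K$. Hence $0$ lies in the weak closure of the convex set $\partial\mathcal K$. By the Hahn--Banach theorem, it lies in its norm closure. \qed

\end{document}
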